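# Spectral dimension and quantum ferromagnetic order on fractal networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the quantum Heisenberg ferromagnet orders on a regular fractal network of fractal dimension $D_F$ and walk dimension $d_w$. For every spin $S$, it is spontaneously magnetized at low temperature if and only if $D_F>d_w$. In the ordered case, free spin waves give the magnetization of every site up to an error of higher order, and Bloch's law takes the form $S-m\asymp T^{D_F/d_w}$. The proof uses no periodicity or self-similarity of the network or of its couplings. It covers every network of polynomial growth and spectral dimension above two whose cutsets have no isolated parts.

---

Whether a magnet orders depends on the geometry that carries it. The Mermin–Wagner theorem [1] excludes order for Heisenberg spins in one and two dimensions, and it is natural to ask what replaces the dimension on a non-periodic network. Torres, Rogan, Kiwi and Valdivia [2] argued from a phenomenological free energy that the infrared obstruction disappears when the fractal dimension satisfies $D_F>1$. They illustrated the proposal with an Ising ring carrying random links.

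Here we treat the question rigorously for the quantum Heisenberg ferromagnet, a model to which the Mermin–Wagner theorem applies. We find a necessary and sufficient condition for order on regular fractals, and the leading temperature dependence of the order parameter. It follows that no value of $D_F$ alone guarantees order.

Several parts of the picture are known. Cassi [3] excluded order on networks where the random walk is recurrent, and Burioni, Cassi and Vezzani [4] studied the converse for classical spins. For percolation, and hence for Ising spins, isoperimetric dimension above one suffices (see Ref. [5] and the work cited there). The quantum ferromagnet is harder because reflection positivity fails [6]. Its spin-wave free energy on $\mathbb Z^3$ was established in Ref. [7], and macroscopic loops on random regular graphs in Ref. [8]. Spontaneous magnetization on hypercubic lattices of dimension at least three was proved only in 2026, by OpenAI [9], and we claim no priority for those lattices. We know of no earlier proof of order, or of a Bloch law, for this model on a fractal.

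We proceed in three stages: i) a spin-wave estimate identifies the criterion; ii) a loop representation shows that reversed spins are dilute; iii) the equation of motion turns diluteness into an asymptotic formula. The outline of ii) uses pins, stable polynomials, conditioning on unpinned loops, and an induction over sparse sets. It follows our recollection of the method of Ref. [9], so we claim no novelty for Lemmas 1 and 2. Our contribution is stage iii) and the part of ii) that works without a lattice. There, composite exchanges carry a walker through small obstacles, and a cutset estimate controls the large ones.

Consider an infinite connected graph of bounded degree, with distance $|x-y|$ and balls $B(x,r)$. The couplings $J_{xy}$ on its edges lie between two positive constants. For a finite region $\Lambda$, with the spins outside held up, let

$$H_\Lambda=-\sum_{\{x,y\}\subset\Lambda}J_{xy}\,\mathbf S_x\cdot\mathbf S_y-S\sum_{x\in\Lambda,\;y\notin\Lambda}J_{xy}S^z_x ,\tag{1}$$

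and let $m_\Lambda(x)=\langle S^z_x\rangle$ at temperature $T=1/\beta$. There is no bulk field. A positive limit of $m_\Lambda(x)$ as $\Lambda$ exhausts the network therefore means that rotation symmetry is spontaneously broken.

A single magnon has the Hamiltonian $(\mathcal Lu)(x)=S\sum_yJ_{xy}[u(x)-u(y)]$. Write $\mathcal E(u)=(u,\mathcal Lu)$ and $p_t=e^{-t\mathcal L}$, and let $\mathcal L_\Lambda$ be the Dirichlet restriction to $\Lambda$. Free bosons would give $S-m(x)=\sum_{l\ge1}p_{l\beta}(x,x)$. On a fractal $p_t(x,x)\asymp t^{-D_F/d_w}$, so the sum converges exactly when the spectral dimension $2D_F/d_w$ exceeds two. We justify this estimate under three hypotheses, each uniform in $x$.

**(V)** $|B(x,r)|\le Cr^D$ for $r\ge1$ and some finite $D$.

**(H)** $p_t(x,x)\le Ct^{-d/2}$ for $t>0$ and some $d>2$.

**(C)** Call a finite set $\Pi$ of edges a *cutset* if it is a minimal set separating some site from infinity, and let $\Pi^*$ be its set of endpoints. There is a constant $\lambda\ge1$ such that, whenever $x\in\Pi^*$, $r\ge1$ and $\Pi^*\not\subset B(x,r)$, the set $\Pi^*$ meets $B(x,\lambda r)\setminus B(x,r)$.

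Condition (C) is a scale-invariant weakening of the cutset condition of Babson and Benjamini [10]. Put $\nu=d/2-1$ and $\kappa=\min(1,\nu)^2/16$.

**Theorem.** *Assume (V), (H) and (C). For every $S\in\{\frac12,1,\dots\}$ there are $T_0>0$ and $C$ such that, for all $T\le T_0$, all finite $\Lambda$ and all $x\in\Lambda$,*

$$\Big|\,S-m_\Lambda(x)-\sum_{l\ge1}e^{-l\beta\mathcal L_\Lambda}(x,x)\Big|\le C\,T^{d/2+\kappa}.\tag{2}$$

*In particular, $m_\Lambda(x)\ge S-CT^{d/2}$.*

We call the network a *regular fractal* if the following hold uniformly in $x$ and $r,t\ge1$.

- (F1) $|B(x,r)|\asymp r^{D_F}$ and $p_t(x,x)\asymp t^{-D_F/d_w}$.
- (F2) For every $u$, $\min_a\sum_{B(x,r)}(u-a)^2$ is at most $Cr^{d_w}$ times the energy of $u$ on the edges inside $B(x,C_0r)$.
- (F3) Some function $\chi$, equal to 1 on $B(x,r)$ and to 0 outside $B(x,2r)$, has $\mathcal E(\chi)\le Cr^{D_F-d_w}$.

These properties follow from two-sided sub-Gaussian heat kernel bounds, which are stable under bounded changes of the couplings [11]. Sierpiński carpets in all dimensions are examples [12]. Such networks exist for every $D_F\ge1$ and $2\le d_w\le D_F+1$ [13].

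**Corollary.** *Let $\Lambda$ exhaust a regular fractal. If $D_F\le d_w$, then $m_\Lambda(x)\to0$ at every $T>0$. If $D_F>d_w$, then (2) holds with $d=2D_F/d_w$, and at low temperature every limit point $m(x)$ satisfies $S-m(x)\asymp T^{D_F/d_w}$.*

*Proof.* The first case is the known Mermin–Wagner argument [1,3]. Bogoliubov's inequality gives $m_\Lambda(x)^2\le C\beta\mathcal E(\varphi)$ for any $\varphi$ supported in $\Lambda$ with $\varphi(x)=1$. The average of the functions in (F3) at radii $4,\dots,4^k$ has energy at most $C/k$.

In the second case (F1) gives (V) and (H). Suppose that (C) fails for $\Pi,x,r$ and a large $\lambda$. Let $U$ be the finite connected set bounded by $\Pi$. Both $U$ and its complement contain paths crossing $B(x,\lambda r)\setminus B(x,r)$, and $\Pi^*$ misses this annulus. With $r'=\lambda r/C_0$, each therefore contains a ball of radius $r'/4$ inside $B(x,r')\setminus B(x,2r)$. The function $(1-\chi)1_U$ has energy at most $\mathcal E(\chi)$ in $B(x,\lambda r)$. By (F2), $r'^{\,D_F}\le Cr'^{\,d_w}r^{D_F-d_w}$, which is false for large $\lambda$. So the Theorem applies. The sum in (2) increases to $\sum_lp_{l\beta}(x,x)\asymp T^{D_F/d_w}$. ∎

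We now prove the Theorem. Throughout, $\beta$ is large, and the constants $c,C$ do not depend on $\beta$, $\Lambda$ or the pins introduced below. Hypothesis (H) implies $p_t(x,y)\le Ct^{-d/2}$ and the Nash inequality [14]

$$\|u\|_2^{2+4/d}\le C\,\mathcal E(u)\,\|u\|_1^{4/d}.\tag{3}$$

A walk is exponentially unlikely to travel a distance $r$ in time less than $cr$. Hence the Green function $g=\int_0^\infty p_t\,dt$ obeys

$$g(x,y)\le C(1+|x-y|)^{-\nu}.\tag{4}$$

We fix the parameters in the following order. Let

$$\eta=\frac{\kappa}{2d},\qquad \varepsilon=\beta^{-d/2+\kappa},\qquad k_*=\lceil\beta^{4d/\nu}\rceil,\qquad L=k_*\beta^2,\qquad R=\beta^\sigma,$$

where the constant $\sigma$ is so large that $R\ge8L$ and $L^{2D}R^{-\nu/2}\le\beta^{-4d}$. Then define the constants

$$\gamma=\min(\nu/2,\eta/\sigma),\qquad q=\sigma D+d+2,\qquad K=\lceil2q\rceil,$$

$$n=\lceil4Kq/\eta\rceil,\qquad\rho=K+n,\qquad M=2K(1+2\rho)^\gamma .$$

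We use Tóth's loop representation [15]. Each spin is the symmetric part of $2S$ spin-$\frac12$ *copies*. Copies at adjacent sites are adjacent, and distances between copies are those between their sites. Up to a constant, $H_\Lambda$ is the sum of $\frac12J_{xy}(1-\tau)$ over adjacent pairs of copies meeting $\Lambda$. Here $\tau$ exchanges the pair if both copies lie in $\Lambda$, and otherwise projects the inner copy on spin up.

Expanding $e^{-\beta H_\Lambda}$ places Poisson *bridges* of rate $J_{xy}/2$ on each such pair during the time $[0,\beta]$. The symmetrization then applies an independent uniform permutation at every site, and time is periodic. A *line* runs forward in time, crosses every bridge it meets, and follows the permutations. At a bridge leaving $\Lambda$ the line *exits* and a new line starts. Lines that exit carry spin up, whereas a closed loop carries either value.

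Divide $[0,\beta]$ into *slots* of length $\delta\asymp\beta^{-\eta/(2K)}$, and regard the permutations as one extra slot. A *point* is a copy in $\Lambda$ at a slot boundary. Given a set $P$ of points, called *pins*, a closed loop avoiding $P$ is *free*, and so are its points. Let $N_P$ be the number of free loops. Let $\mu_P$, with expectation $E_P$, be the law of the bridges and permutations reweighted by $2^{N_P}$. Its normalization $Z_P$ decreases as $P$ grows. The thermal state corresponds to $\mu_\emptyset$, and only free points can carry spin down.

A set $A$ of points at a common time is *sparse* if $|A\cap B(x,r)|\le Mr^\gamma$ for all $x$ and $r\ge1$. Stage ii) consists in proving that

$$\mu_P(\text{all points of }A\text{ are free})\le\varepsilon^{|A|}\qquad\text{for every sparse }A,\tag{5}$$

whatever the pins $P$. For a set $A$ of pins, let $X_A$ count the lines leaving $A$ whose next pin exists and lies in $A$.

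**Lemma 1.** *If $A$ is nonempty and disjoint from $P$, the left side of (5) is at most $(2E_{P\cup A}X_A/|A|)^{|A|}$.*

*Proof.* The set $A$ is free for $P$ exactly when $X_A=|A|$ for the pins $P\cup A$. In that case $N_P\le N_{P\cup A}+|A|$. Since $Z_P\ge Z_{P\cup A}$, the left side is at most $2^{|A|}\mu_{P\cup A}(X_A=|A|)$. We show that the generating polynomial of $X_A$ has only real zeros. Then $X_A$ is distributed as a sum of $|A|$ independent Bernoulli variables, and the arithmetic–geometric mean inequality finishes the proof.

A polynomial is *stable* if it has no zeros with all variables in the open upper half-plane. The following operations give stable polynomials or zero [16]: products, derivatives in nonnegative directions, real specialization, equating variables, and limits at bounded degree.

Approximate the bridges and permutations by a finite circuit of independent random transpositions. To a circuit with input variables $x_i$ and output variables $y_j$, attach

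$$\Phi=\mathbb E\Big[2^{\#\text{closed loops}}\prod_i(x_i+y_{\pi(i)})\Big],$$

where $\pi(i)$ is the output reached from input $i$. A wire gives $x+y$. A transposition performed with probability $\theta$ gives

$$(1-\theta)(x_1+y_1)(x_2+y_2)+\theta(x_1+y_2)(x_2+y_1).$$

This is stable, because $x\mapsto(x+y_1)/(x+y_2)$ maps the upper half-plane onto a disk or a point, which is convex and omits zero.

Joining an output $y$ to an input $x$ amounts to applying $\partial_x+\partial_y$ at $x=y=0$. Indeed, this sends $(x_a+y)(x+y_b)$ to $x_a+y_b$, and sends $x+y$ to 2. Make all the joins except those at pins and at the outer ends of boundary transpositions. The resulting $\Phi$ is stable. Differentiate it in $x_i$ for $i\notin A$, and set $x_i=0$ for $i\in A$. Set $y_j=z$ for $j\in A$ and $y_j=1$ otherwise. In the limit we obtain the real stable polynomial $Z_{P\cup A}E_{P\cup A}z^{X_A}$. ∎

To estimate $X_A$ we construct a Markov chain. A chain confined to neighboring non-free points could be trapped by a few free lines. We therefore isolate sequences of bridges that jump over them.

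A *track* is a self-avoiding path of copies with edges $e_1,\dots,e_l$, where $l\le K$, all of whose vertices except possibly the last lie in $\Lambda$. The time-ordered bridge pattern $e_1,\dots,e_l,\dots,e_1$ exchanges the two ends and returns every interior line to its place. Color the tracks with a bounded number of colors, so that tracks of one color are vertex-disjoint. Assign the colors cyclically to the slots. A *round* consists of one slot of each color, and a *block* consists of $n$ rounds. We adjust $\delta$ so that $[0,\beta]$ is a whole number of blocks.

In a slot of its color, a track is a *gate* if either no bridge touches it, or the bridges touching it form exactly the pattern above. Condition on the permutations and on all bridges not belonging to gates. Changing the state of one gate does not affect which other tracks are gates. Before reweighting, the gates are therefore independent transpositions. The odds of a transposition are $\delta^{2l-1}/(2l-1)!$ times the product of the rates in its pattern. Its probability $\theta$ thus satisfies

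$$\theta(1-\theta)\ge c\delta^{2K}\ge c\beta^{-\eta}.\tag{6}$$

Now condition also on the set of free points and on the states of the gates with a free end. Call the other gates *hidden*. The weight $2^{N_P}$ is fixed by this information. Under $\mu_P$, the hidden gates therefore have their product law, conditioned on the event $\mathcal A$ that they create no further free loop.

Let $A\subset P$ lie at one time. Let $f(i)$ be the conditional probability that the next pin on the line leaving $i$ exists and lies in $A$. It vanishes at free points. Copies outside $\Lambda$ count as non-free and always have the value 0.

**Lemma 2.** *Going backward through a slot, $f$ evolves as follows.*

1. *The values at pins are replaced by 1 on $A$ and by 0 elsewhere.*
2. *The values $a,a'$ at the ends of a hidden gate become $(1-\theta)a+\theta a'$ and $\theta a+(1-\theta)a'$, except that an outside copy keeps the value 0.*
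3. *The other values are carried back along their lines, which the conditioning determines. A line that exits receives 0.*

*Proof.* Only rule 2 needs an argument, which is a cancellation of Fomin's type [17]. Let $\omega\in\{0,1\}$ be the state of the gate. For the two lines leaving it, let $I,I'$ indicate that the first pin met lies in $A$. It suffices to show that $1_{\mathcal A}(I'-I)$ does not depend on $\omega$, since $\omega$ can then be replaced by $\theta$ in the conditional mean of $I+\omega(I'-I)$.

Follow both lines until they meet a pin, exit, or re-enter the gate. If neither re-enters, then $\mathcal A$, $I$ and $I'$ do not depend on $\omega$. If one re-enters, then for each $\omega$ it either closes a free loop, so that $\mathcal A$ fails, or continues along the other line, so that $I=I'$. The product then vanishes for both states. ∎

These are the backward equations of a Markov chain on the non-free points, absorbed at pins and outside $\Lambda$. Its transition matrices have row and column sums at most one, so they contract every $\ell^p$ norm. Rule 1 raises $\|f\|_2^2$ by at most $|A|$ per period. By periodicity, $\|f\|_2^2$ loses at most $|A|$ in any block that does not contain the time of $A$.

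Call a site $x$ *good* in a block if $B(x,2\rho)$ contains fewer than $K$ free points at the start of the block and is touched by fewer than $n$ bridges during it. Otherwise $x$ is *bad*. An edge is *open* if it has a good endpoint. Let $Q(u)$ be the sum of $[u(x)-u(y)]^2$ over the open edges.

**Lemma 3.** *Evolve a nonnegative function on the non-free points through a block, either by the rules of Lemma 2 with all pins set to zero, or forward by their adjoints. Let $F$ be the result, extended by zero, and let $u(x)$ be its maximum on $B(x,K)$. Then $Q(u)$ is at most $C\beta^\eta$ times the loss of squared $\ell^2$ norm in the block.*

*Proof.* At a hidden gate let $\Delta$ be the difference of the two values, and at a pin let $\Delta$ be the value erased. Either operation changes each value by at most $|\Delta|$. By (6), it lowers the squared norm by at least $c\beta^{-\eta}\Delta^2$. For a good site $x$, let $\Sigma_x$ be the sum of $|\Delta|$ over the boundedly many operations touching $B(x,\rho)$ in the block.

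In some round, no bridge touches $B(x,2\rho)$. During that round $B(x,\rho)$ holds a fixed set of fewer than $K$ free copies, since too few bridges are available to bring a line there from outside $B(x,2\rho)$. Join any two non-free copies of $B(x,\rho)$ by a self-avoiding path in that ball. Consecutive non-free copies on the path either both lie outside $\Lambda$ or are the ends of a track. That track is a hidden gate in its slot of the round. Hence all values at non-free copies of the ball during the round differ by at most $C\Sigma_x$.

Take a non-free point of $B(x,K+1)$ at the time of $F$. Follow its line to that round, ignoring hidden gates and pins, and stop at the outside copy if the line leaves $\Lambda$. It stays in $B(x,\rho)$, and its value changes by at most $\Sigma_x$. So $F$ varies by at most $C\Sigma_x$ over the non-free copies of $B(x,K+1)$.

For a neighbor $y$ of $x$, both $B(x,K)$ and $B(y,K)$ contain such a copy. Thus $|u(x)-u(y)|\le C\Sigma_x$. Squaring and summing over the good sites proves the lemma. ∎

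Next we control the bad sites at all distances. The binary sets used below are a standard device in dependent percolation [18]. Call a site *enclosed* if its cluster of open edges is finite.

**Lemma 4.** *Suppose (5) holds for $P$, and fix a block. Under $\mu_P$, each site is bad or enclosed with probability at most $C\beta^{-q}$. Moreover, for each deterministic, finitely supported $h\ge0$ there is a random variable $\Xi$ such that, for all finitely supported $u$,*

$$\sum_{y\text{ not enclosed}}h(y)|u(y)|\le\sqrt{\Xi\,Q(u)},\qquad E_P\Xi\le C(h,gh).\tag{7}$$

*Proof.* Let $\ell_j=(4\rho+1)\Theta^j$, with an integer $\Theta\ge\max(6\lambda,2^{1/\gamma})$. The only 0-set at $x$ is $\{x\}$. A $(j+1)$-set at $x$ is the union of a $j$-set at $x$ and a $j$-set at some $x'$ with $3\ell_j<|x-x'|\le3\lambda\ell_j$. Induction gives three facts.

- A $j$-set at $x$ has $2^j$ sites, lies in $B(x,\ell_j)$, and its constituent $i$-sets are more than $\ell_i$ apart. It therefore has at most $2r^\gamma$ sites in any ball of radius $r\ge1$.
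- There are at most $C^{2^j}$ such sets, since the maximal counts obey $n_{j+1}\le C\ell_{j+1}^Dn_j^2$.
- By (C), if $\operatorname{diam}\Pi^*>\ell_j$, then $\Pi^*$ contains a $j$-set at each of its sites.

Let $Y'$ be a subset of a $j$-set $Y$. Any choice of $K$ simultaneous points in each ball $B(y,2\rho)$, $y\in Y'$, is sparse. By (5), the probability that all these balls have at least $K$ free points is at most $(C\varepsilon^K)^{|Y'|}$.

Adding a bridge changes $N_P$ by at most one. The factorial moments of the bridges under $\mu_P$ are therefore bounded by those of a Poisson process with doubled rates. So all the balls are touched by at least $n$ bridges with probability at most $(C\delta^n)^{|Y'|}$. If all of $Y$ is bad, at least half of it is bad for the same reason. Hence

$$\mu_P(Y\text{ is bad})\le\big[C(\varepsilon^{K/2}+\delta^{n/2})\big]^{|Y|}\le(C\beta^{-q})^{|Y|}.$$

Let $r(x)$ be the least integer $r\ge0$ with this property: for every cutset with $x\in\Pi^*$, either $\Pi^*\subset B(x,r)$, or $\Pi^*\cap B(x,r)$ contains a good site. Then $r(x)=0$ for good $x$, and $r(x)>\ell_j$ forces a bad $j$-set at $x$. It follows that

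$$E_P\,r(x)^k\le C_k\beta^{-q}\qquad(k\ge1).\tag{8}$$

If $y$ is enclosed, it is separated from infinity by a cutset with $\Pi^*$ entirely bad. Then $|\Pi^*|\le Cr(x)^D$ for every $x\in\Pi^*$. The walk from $y$ must visit $\Pi^*$, so $\sum_{x\in\Pi^*}g(y,x)\ge c$. By (4), some $x$ has $r(x)^D\ge c(1+|x-y|)^\nu$. Markov's inequality, (8) with large $k$, and (V) bound the probability of this by $C\beta^{-q}$.

Suppose $y$ is not enclosed. Take any infinite self-avoiding path from $y$, and let $\mathcal T$ be the union of the balls $B(x,r(x))$ along it. We claim that the open edges touching $\mathcal T$ connect $y$ to infinity. Otherwise, the boundary of the cluster of $y$ formed by these edges contains a cutset $\Pi$ separating $y$ from infinity, with no open edge touching $\mathcal T$. The path meets $\Pi^*$ at some $x$, and $\Pi^*\cap B(x,r(x))$ has no good site. Thus $\Pi^*\subset B(x,r(x))$ is entirely bad and $y$ is enclosed, a contradiction.

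Let $a(z)$ be the sum of $|u(z)-u(z')|$ over the open edges at $z$. The claim gives

$$|u(y)|\le\sum_{x\in\text{path}}\ \sum_{z\in B(x,r(x))}a(z).$$

The electric current of the potential $gh$ is acyclic and has source $h$. Following it at random gives a measure on infinite self-avoiding paths, with mass $h(y)$ starting at $y$ and mass through each edge at most the current [19]. The mass $w(x)$ through $x$ therefore satisfies $\|w\|_2^2\le C(h,gh)$. Integrating over the paths and using Cauchy–Schwarz gives the first part of (7), with

$$\Xi=C\sum_z\Big(\sum_xw(x)\,1\{r(x)\ge|x-z|\}\Big)^2 .$$

By (8) and (V), the kernel $\mu_P(r(x)\ge|x-z|)^{1/2}$ has bounded row and column sums. Minkowski's inequality and Schur's test give $E_P\Xi\le C\|w\|_2^2$. ∎

We can now bound the returns. For $i,j$ at the time of $A$, let $G_l(i,j)$ be the probability that the chain started at $i$ arrives at $j$ after $l$ periods without earlier absorption. Set $G_l=0$ if either point is free, and put

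$$f_k(i)=f(i)-\sum_{l=1}^k\sum_{j\in A}G_l(i,j).$$

**Lemma 5.** *Suppose (5) holds for $P$. Let $A\subset P$ and $A'$ be sparse sets at the same time, with $|A'|=|A|$. For $0\le k\le\beta$,*

$$E_P\sum_{i\in A'}f_k(i)\le C|A|\,\beta^{-d/2+\kappa/2}(k+1)^{-\nu}.\tag{9}$$

*Proof.* Let $b$ be the first block after the time of $A$ that does not contain this time. Build $u$ from $f$ at the start of $b$, as in Lemma 3. Then $Q(u)\le C\beta^\eta|A|$.

Call $i$ *clear* if all sites of $B(i,R)$ are good in every block and no site of $B(i,R+1)$ is enclosed in $b$. By Lemma 4, this fails with probability at most $C\beta^2R^D\beta^{-q}=C\beta^{-d}$. Since $f_k\le1$, the points that are not clear contribute at most $C|A|\beta^{-d}$.

Let $i$ be clear and non-free. Among good sites the chain moves at most $\rho$ per slot, so it stays in $B(i,L)$ for $k_*+1$ periods. Evolve a unit point mass forward from $i$, or backward from a point of $B(i,L)$, for at most this long. All edges near its support are open. By Lemma 3 and (3), its squared norms $\alpha$ before a block and $\alpha'$ after it satisfy

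$$\alpha'^{\,1+2/d}\le C\beta^\eta(\alpha-\alpha').$$

The squared norm therefore halves from level $\alpha$ within $C\beta^\eta\alpha^{-2/d}$ blocks, and a period contains at least $c\beta$ blocks. Splitting $l$ periods in the middle and using Cauchy–Schwarz gives

$$G_l(i,j)\le C(l\beta^{1-\eta})^{-d/2}\qquad(l\le k_*).\tag{10}$$

At most $MR^\gamma\le M\beta^\eta$ points of $A$ can be reached. Since $\eta(1+d/2)\le\kappa/2$, the periods $k<l\le k_*$ contribute at most the right side of (9).

By Lemma 2, what remains of $f_k(i)$ is at most $(\psi_i,u)$. Here $\psi_i$ is the distribution on sites of the surviving chain at the first start of $b$ after $k_*$ periods. It has mass at most one and is supported in $B(i,L)$. By (10), $\|\psi_i\|_\infty\le Ck_*^{-d/2}$, and so

$$(\psi_i,g\psi_i)\le C\int_0^\infty\min(k_*^{-d/2},t^{-d/2})\,dt\le Ck_*^{-\nu}\le C\beta^{-4d}.$$

Let $h_{i,x}$ be the exit distribution from $B(i,R)$ of the walk generated by $-\mathcal L$, started at $x$. In this ball write $u(x)=(h_{i,x},u)+v_i(x)$, and put $v_i=0$ outside it. By the Dirichlet principle, $\mathcal E(v_i)$ is at most the energy of $u$ on the edges touching the ball. These edges are open, and each is counted for at most $C\beta^\eta$ points of $A'$. Since $(\psi_i,v_i)^2\le(\psi_i,g\psi_i)\,\mathcal E(v_i)$,

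$$\sum_{i\text{ clear}}|(\psi_i,v_i)|\le C\beta^{-2d}\big(|A|\,\beta^\eta Q(u)\big)^{1/2}\le C|A|\beta^{-d}.$$

The harmonic parts sum to at most the left side of (7), for the deterministic function

$$h=\sum_{i\in A'}\sum_{x\in B(i,L)}h_{i,x}.$$

Because $g$ is superharmonic, $(h_{i,x},gh_{j,y})\le(h_{i,x},g(\cdot,y))\le g(x,y)$. Apply (4) to the middle expression when $|i-j|\le R/2$, and to the last one otherwise. Both cases give $C(R+|i-j|)^{-\nu}$. Sparseness then yields

$$(h,gh)\le C|A|L^{2D}R^{\gamma-\nu}\le C|A|\beta^{-4d}.$$

By (7), the harmonic parts contribute at most $C|A|\beta^{-d}$ in expectation. Finally, $\beta^{-d}\le C\beta^{-d/2}(k+1)^{-\nu}$ for $k\le\beta$. ∎

The bound (5) now follows by downward induction on the finite set $P$. It is trivial if $A$ is empty or meets $P$, and in particular when every point is pinned. Otherwise, (5) holds for $P\cup A$ by the induction hypothesis. Lemma 5 with $A'=A$ and $k=0$ gives

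$$2E_{P\cup A}X_A/|A|\le C\beta^{-d/2+\kappa/2}\le\varepsilon,$$

and Lemma 1 completes the step. The required size of $\beta$ is independent of $\Lambda$ and $P$. Already $m_\Lambda(x)\ge S(1-\varepsilon)$, so the system is ordered.

For stage iii) we need two consequences. Let $n_x=S-S_x^z$. Every set of at most three simultaneous points is sparse. Hence, for any set $U$ of at most four sites,

$$\Big\langle1\Big\{\sum_{x\in U}n_x\ge k\Big\}\Big\rangle\le C\varepsilon^k\qquad(k=1,2,3).\tag{11}$$

Next let $\Gamma_{xy}=\langle S_x^-S_y^+\rangle$ and $W=e^{-\beta\mathcal L_\Lambda/2}$. For distinct copies $i,j$ at time zero, inserting $s_i^-s_j^+$ in the trace requires the line from $i$ to reach $j$, and each loop avoiding $j$ has weight 2. Thus

$$0\le\langle s_i^-s_j^+\rangle=\frac{Z_{\{j\}}}{Z_\emptyset}E_{\{j\}}f(i)\le E_{\{j\}}f(i),$$

where $P=A=\{j\}$. Use (9) with $A'=\{i\}$, together with $\sum_iG_l(i,j)\le1$ and $W^k(x,y)\le C(k\beta)^{-d/2}$. The last bound also covers the term $i=j$. We obtain

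$$0\le(W^k\Gamma W^k)_{xy}\le Ck(k\beta)^{-d/2}+C\varepsilon k^{-\nu}\le C\varepsilon k^{-\nu}\qquad(1\le k\le\beta).\tag{12}$$

For real $\varphi$ supported in $\Lambda$, write $S^-[\varphi]=\sum_x\varphi(x)S_x^-$. The commutation relations give

$$[H_\Lambda,S^-[\varphi]]=S^-[\mathcal L_\Lambda\varphi]+\mathcal J[\varphi],$$

$$\mathcal J[\varphi]=\sum_{\{x,y\}\subset\Lambda}J_{xy}[\varphi(x)-\varphi(y)]\,(n_xS_y^--n_yS_x^-).$$

The edge operator $\mathcal J_e=n_xS^-_y-n_yS^-_x$ annihilates states with no reversed spin on $e$, and its range has at least two. By (11), $\langle\mathcal J_e^*\mathcal J_e\rangle\le C\varepsilon$ and $\langle\mathcal J_e\mathcal J_e^*\rangle\le C\varepsilon^2$. For disjoint edges, $\mathcal J_e^*\mathcal J_{e'}=\mathcal J_{e'}\mathcal J_e^*$ is supported on states with at least three reversed spins on $e\cup e'$, so its mean is $O(\varepsilon^3)$. For $\|\varphi\|_1\le1$ it follows that

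$$\langle\mathcal J^*\mathcal J\rangle\le C\big(\varepsilon\,\mathcal E(\varphi)+\varepsilon^3\big),\qquad\langle\mathcal J\mathcal J^*\rangle\le C\big(\varepsilon^2\mathcal E(\varphi)+\varepsilon^3\big).\tag{13}$$

For an operator $O$, put $\|O\|^2=\langle O^*O\rangle$ and $O(t)=e^{-tH_\Lambda}Oe^{tH_\Lambda}$. The spectral decomposition shows that $\|O(t)\|^2$ is log-convex in $t$, and that

$$\langle O'(\beta/2)^*\,O(\beta/2)\rangle=\langle OO'^*\rangle.\tag{14}$$

Let $\varphi_t=e^{-t\mathcal L_\Lambda}1_x$. By (H), its energy satisfies $\mathcal E_t\le C(1+t)^{-1-d/2}$, so $\int_0^\infty\mathcal E_t^{1/2}dt\le C$. Duhamel's formula reads

$$S^-[W1_x]-S_x^-(\beta/2)=\int_0^{\beta/2}\mathcal J[\varphi_t]\,(\beta/2-t)\,dt .$$

We bound the integrand by log-convexity between the two estimates (13). For $t\ge\beta/4$, its norm is at most $C(\varepsilon^{1/2}\mathcal E_t^{1/2}+\varepsilon^{3/2})$. For $t\le\beta/4$ we may use their geometric mean, which gives $C(\varepsilon^{3/4}\mathcal E_t^{1/2}+\varepsilon\mathcal E_t^{1/4}+\varepsilon^{3/2})$. With $\kappa_0=\min(1,\nu)/4$, integration yields

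$$\|S^-[W1_x]-S_x^-(\beta/2)\|\le C\varepsilon^{1/2}\big(\beta^{-\nu/2}+\varepsilon^{1/4}+(\beta\varepsilon)^{1/2}+\beta\varepsilon\big)\le C\varepsilon^{1/2}\beta^{-\kappa_0}.$$

Insert this into (14) with $O=S_x^-$ and $O'=S_y^-$. We have $\|S_x^-(\beta/2)\|^2=\Gamma_{xx}\le C\varepsilon$, $\langle S_y^+S_x^-\rangle=\Gamma_{xy}+2m_\Lambda(x)\delta_{xy}$ and $m_\Lambda=S+O(\varepsilon)$. Therefore, uniformly in the matrix entries,

$$\Gamma=W\Gamma W+2SW^2+O(\varepsilon\beta^{-\kappa_0}).$$

The matrix $W$ is symmetric and substochastic, so it preserves entrywise bounds. Iterate $k$ times, bound the remainder by (12), and bound the tail of the series by (H):

$$\Gamma=2S\sum_{l\ge1}W^{2l}+O\big(k\varepsilon\beta^{-\kappa_0}+\varepsilon k^{-\nu}\big).$$

For $k=\lceil\beta^{\kappa_0/2}\rceil$ the error is $O(\varepsilon\beta^{-2\kappa})=O(\beta^{-d/2-\kappa})$. Finally, $S_x^-S_x^+=2Sn_x-n_x(n_x-1)$, so (11) gives $\Gamma_{xx}=2S[S-m_\Lambda(x)]+O(\varepsilon^2)$. This proves (2). ∎

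To summarize, the quantum Heisenberg ferromagnet on a regular fractal orders exactly when $D_F>d_w$, and free spin waves then give its magnetization deficit to leading order. Since $d_w\ge2$, no regular fractal with $1<D_F\le2$ orders, while for every $D_F>2$ there are both ordered and disordered examples. For this model, the criterion $D_F>1$ of Ref. [2] must therefore be replaced by spectral dimension greater than two. Our theorem does not address networks that violate (V) or (C), which include small-world networks of exponential growth.
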